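\documentclass[reqno]{amsart}
\usepackage{amssymb}
\title[Serrin's theorem for measurable sets]{A geometric approach to Serrin's theorem for measurable sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theorema}{Theorem A}
\newtheorem*{theoremb}{Theorem B}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\dH}{\,d\mathcal{H}^{n-1}}

\begin{document}
\begin{abstract}
We prove that a measurable set of finite volume in $\R^n$, $n\ge2$, is a volume-constrained critical point of the torsional rigidity, or of the first Dirichlet eigenvalue, if and only if it is a finite union of disjoint equal balls. The set is not assumed to be open or bounded, to have finite perimeter, or to satisfy a density estimate. The result extends to general semilinear equations. The main step is a sharp gradient bound for domain variation solutions that are a priori only of class $W^{1,2}$.
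\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Consider an elastic bar with cross-section $\Om$, or a membrane of shape $\Om$ fixed along its edge. The reciprocal of the torsional rigidity of the bar and the first eigenvalue of the membrane are the cases $q=1$ and $q=2$ of
\[
\Lambda_q(\Om)=\min\Big\{\int|\nabla v|^2:\ v\in W^{1,2}(\R^n),\ v=0\text{ a.e. outside }\Om,\ \int|v|^q=1\Big\}.
\]
This number is defined for every measurable set $\Om\subset\R^n$ with $0<|\Om|<\infty$. By the inequalities of Saint-Venant and Faber--Krahn, balls minimize it among sets of given volume. The present paper is concerned with its critical points.

Let $\Om_t=(\mathrm{id}+t\phi)(\Om)$. We call $\Om$ \emph{critical} for $\Lambda_q$ if there is a Lagrange multiplier $\kappa\in\R$ such that $J=\Lambda_q+\kappa|\cdot|$ satisfies
\begin{equation}\label{crit}
\limsup_{t\searrow0}\frac{J(\Om_t)-J(\Om)}{t}\le0\quad\text{for every }\phi\in C^1_0(\R^n;\R^n).
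\end{equation}
When $t\mapsto J(\Om_t)$ is differentiable at $0$ for all $\phi$, as it always is for $q=1$, this says that the derivative vanishes. The one-sided form also admits a multiple first eigenvalue.

If $\Om$ is a smooth bounded domain, Hadamard's formula turns \eqref{crit} into an overdetermined problem
\begin{equation}\label{serrin}
-\Delta u=f(u),\ u>0\ \text{ in }\Om,\qquad u=0,\ |\nabla u|=1\ \text{ on }\partial\Om,
\end{equation}
with $f$ constant or linear. Serrin \cite{Se} proved in 1971 that $\Om$ is then a ball, and Weinberger \cite{We} gave a second proof for constant $f$. Smoothness of the boundary was later replaced by the requirement that $|\nabla u|$ tend to $1$ uniformly at $\partial\Om$; see Garofalo and Lewis \cite{GL}, Vogel \cite{Vo} and Brock \cite{Br2}. Prajapat \cite{Pr} allowed one corner or cusp.

For constant $f$, Figalli and Zhang \cite{FZ} treated bounded indecomposable sets of finite perimeter, with the boundary condition taken in the sense of distributions. They assume the density bound $\mathcal H^{n-1}(B_r(x)\cap\partial^*\Om)\le Cr^{n-1}$. Without that bound the distributional problem has planar solutions other than disks, found by Zhang (see the accounts in \cite{DHN,LY}). De Philippis, Hirsch and Nahon \cite{DHN} recently showed that in two dimensions stationarity under domain variations implies Lipschitz continuity, and that those examples are not critical points. For the perimeter functional, the critical sets were classified with no regularity hypothesis by Delgadino and Maggi \cite{DM}.

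This leaves two questions:
\begin{itemize}
\item[(i)] Does criticality force the function $u$ to be Lipschitz continuous in every dimension?
\item[(ii)] Is every critical set a union of balls?
\end{itemize}
To our knowledge, (i) has been open for $n\ge3$. Lipschitz continuity is a standing hypothesis in the theory of non-minimizing free boundaries of Kriventsov and Weiss \cite{KW}, who ask whether it is needed; see also \cite{FR}. Question (ii) has been answered only under additional hypotheses such as those above. We answer both questions affirmatively.

\begin{theorema}
Let $n\ge2$ and $q\in\{1,2\}$. A measurable set $\Om\subset\R^n$ with $0<|\Om|<\infty$ is critical for $\Lambda_q$ if and only if it is, up to a null set, a finite union of disjoint open balls of equal radius.
\end{theorema}

The balls may touch. Theorem A follows from a result on \emph{variational solutions} of \eqref{serrin}, for which the condition $|\nabla u|=1$ is expressed by domain variations (Definition \ref{var}). We write $S$ for the set of points all of whose neighborhoods meet the complement of $\Om$ in positive measure.

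\begin{theoremb}
Let $n\ge2$, let $f$ be continuous on $[0,\infty)$, and let $(u,\Om)$ be a variational solution of \eqref{serrin} in an open set $X\subset\R^n$.

{\rm(i)} The function $u$ is locally Lipschitz continuous in $X$, it vanishes on $S$, and
\[
\limsup_{X\setminus S\ni y\to x}|\nabla u(y)|\le1\quad\text{for every }x\in X\cap\partial S.
\]

{\rm(ii)} Suppose that $X=\R^n$, $0<|\Om|<\infty$ and $f\in C^\infty((0,\infty))$. Then $\Om$ is, up to a null set, a finite union of disjoint open balls, and in each of them $u$ is a radial classical solution of \eqref{serrin}.
\end{theoremb}

As in \cite{DM}, our formulation does not see null sets. Theorem A also holds, with the same proof, for the usual space $W^{1,2}_0(\Om)$ on open sets without slits, meaning that $\Om=\R^n\setminus S$. This includes every open set that is the interior of its closure. Slits do have to be excluded. If one removes from a ball the nodal sphere of its second radial eigenfunction, the resulting open set satisfies \eqref{crit} for the first eigenvalue in $W^{1,2}_0$. We make no claim about Lipschitz continuity in the presence of slits.

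Our blow-up analysis shares several tools with the work of Varvaruca and Weiss \cite{VW} on the Stokes conjecture. They remove structural assumptions on a non-minimizing free boundary by sorting its points according to the density given by a monotonicity formula. Where the solution does not follow the scaling of the equation, they turn the density into a bound on a nonlinear frequency and blow up after dividing by the actual size of the solution. In \cite{VW} this is done at points of highest density, where the solution is too small. Here the danger is that it is too large. We observe that the points of density \emph{zero} are dense in $S$, and that they yield a bound in the monotonicity formula on all of $S$, with an error that disappears precisely where $u$ is steep. It follows that a solution of slope greater than $1$ is close to a wedge $|a\cdot x|$. A linearization then shows that such a slope persists at all smaller scales, which is impossible at a point of density zero.

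For the symmetry we use Brock's continuous Steiner symmetrization \cite{Br}, first combined with domain derivatives by Brock and Henrot \cite{BH}. The obstacle is that $|\nabla u|$ need not be close to $1$ near the boundary: there may be degenerate points, and walls with the positive phase on both sides. We show that degenerate points do not contribute to the first variation, and that by Theorem B(i) the walls contribute with the favorable sign.

\section{Notation}
We write $|A|$ for the Lebesgue measure of $A$, $\chi_A$ for its characteristic function and $\partial^*A$ for its reduced boundary. Balls $B_r(x)$ are open, $B_r=B_r(0)$ and $\omega_n=|B_1|$. The outer normal is $\nu$, and $a^\pm=\max(\pm a,0)$. For an open set $X$ and $0<\tau\le1$ let
\[
X_\tau=\{x\in X:\dist(x,\R^n\setminus X)>\tau\},
\]
so that $X_\tau=\R^n$ if $X=\R^n$. We put $G(s)=\int_0^sf$. Constants may depend on $n$, $\tau$ and the solution under consideration. A \emph{wedge} is the absolute value of a non-constant affine function.

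\section{Variational solutions and the monotonicity formula}
Let $X\subset\R^n$ be open, let $\Om\subset X$ be measurable, and put $\chi=\chi_\Om$ and
\[
S=\{x\in X:|(B_r(x)\cap X)\setminus\Om|>0\text{ for all }r>0\}.
\]
The set $S$ is closed in $X$, and $\chi=1$ a.e. in $X\setminus S$.

\begin{definition}[Variational Solution]\label{var}
Let $u\in W^{1,2}_\loc(X)\cap L^\infty(X)$ be nonnegative, with $u=0$ a.e. outside $\Om$. We call $(u,\Om)$ a \emph{variational solution} of \eqref{serrin} in $X$ if the following hold.

(i) $\int\nabla u\cdot\nabla\zeta=\int f(u)\zeta$ for all $\zeta\in C^1_0(X\setminus S)$, and for all $\zeta=\eta\,g(u)$ with $\eta\in C^1_0(X)$, $g$ Lipschitz and $g(0)=0$.

(ii) For all $\phi\in C^1_0(X;\R^n)$,
\begin{equation}\label{dv}
\int\Big(\big(|\nabla u|^2-2G(u)+\chi\big)\dv\phi-2\nabla u\,D\phi\,\nabla u\Big)=0.
\end{equation}
\end{definition}

All test functions in (i) vanish a.e. outside $\Om$. Condition (i) implies that $u\in C^1(X\setminus S)$. Choosing $g(s)=s$, and then $g(s)=\min(s/\eps,1)$ with $\eps\to0$, we find that
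\begin{equation}\label{outer}
\Delta(u^2)=2|\nabla u|^2-2uf(u)\quad\text{and}\quad\Delta u\ge-C\quad\text{in }X
\end{equation}
in the sense of distributions.

\begin{lemma}\label{arevar}
If $\Om$ is critical for $\Lambda_q$, $q\in\{1,2\}$, then there is a variational solution $(u,\Om)$ in $\R^n$ with $f(s)=cs^{q-1}$ for some $c>0$.
\end{lemma}

The proof is given in the Appendix. From now on $(u,\Om)$ is a fixed variational solution. For $B_r(x)\subset\subset X$ let
\[
I_x(r)=r^{-n}\int_{B_r(x)}|\nabla u|^2,\qquad H_x(r)=r^{-n-1}\int_{\partial B_r(x)}u^2\dH,
\]
\[
A_x(r)=r^{-n}\int_{B_r(x)}\chi,\qquad \sigma(x,r)=r^{-1}\|u\|_{L^\infty(B_r(x))}.
\]
We call $\sigma(x,r)$ the \emph{slope} of $u$ in $B_r(x)$. The next formula is that of Weiss \cite{W98}, with lower order terms; compare \cite[Theorem 3.5]{VW}.

\begin{theorem}[Monotonicity Formula]\label{mon}
The function $\Phi_x=I_x-H_x+A_x$ satisfies, for $0<\rho<r$,
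\[
\Phi_x(r)-\Phi_x(\rho)=2\int_{B_r(x)\setminus B_\rho(x)}\frac{((y-x)\cdot\nabla u-u)^2}{|y-x|^{n+2}}\,dy+\int_\rho^rK(t)\,dt,
\]
where $|K(t)|\le C\sigma(x,t)$, and $K=0$ if $f=0$. Moreover, for a.e. $r$,
\begin{equation}\label{Hprime}
\big|rH_x'(r)-2(I_x(r)-H_x(r))\big|\le C.
\end{equation}
\end{theorem}

\begin{proof}
Let $x=0$. Testing \eqref{dv} with $y$ times a radial cut-off function, and using radial test functions in \eqref{outer}, we obtain for a.e. $r$
\begin{align*}
\int_{B_r}\big((n-2)|\nabla u|^2+n\chi-2nG(u)\big)&=r\int_{\partial B_r}\big(|\nabla u|^2+\chi-2G(u)-2u_\nu^2\big),\\
\int_{B_r}\big(|\nabla u|^2-uf(u)\big)&=\int_{\partial B_r}uu_\nu .
\end{align*}
Since $rH'=2r^{-n}\int_{\partial B_r}uu_\nu-2H$, the second identity gives \eqref{Hprime}. The two identities together give
\[
\Phi'(r)=2r^{-n}\int_{\partial B_r}\Big(u_\nu-\frac ur\Big)^2+2r^{-n-1}\Big(r\int_{\partial B_r}G(u)-\int_{B_r}\big(nG(u)+uf(u)\big)\Big).
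\]
It remains to note that $|G(u)|+|uf(u)|\le Cu$.
\end{proof}

\section{Densities and frequency}
Let $Z$ be the set of points $x\in X$ at which $I_x(r)+A_x(r)\to0$ as $r\searrow0$. It contains almost every point of $X\setminus\Om$, so it is a dense subset of $S$. At $x\in Z$ the Poincar\'e inequality gives $\int_{B_r(x)}u^2=o(r^{n+2})$. Since $\Delta u\ge-C$, it follows that
\begin{equation}\label{Z}
\sigma(x,r)\to0\quad\text{and}\quad\Phi_x(r)\to0\quad\text{as }r\searrow0,\qquad x\in Z.
\end{equation}

\begin{lemma}\label{dens}
For $x\in S\cap X_\tau$ and $0<r\le\tau/2$ we have $\sigma(x,r)\le Cr^{-1/2}$, $|\Phi_x(r)|\le C$ and
\begin{equation}\label{beta}
\beta(x,r):=\int_{B_r(x)}\frac{((y-x)\cdot\nabla u-u)^2}{|y-x|^{n+2}}\,dy\le C.
\end{equation}
In particular $u$ is continuous and vanishes on $S$.
\end{lemma}

\begin{proof}
Since $\Delta u\ge-C$,
\begin{equation}\label{supH}
\sigma(x,r)^2\le C(1+H_x(2r))\quad\text{for }r\le\tau/4.
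\end{equation}
Let $x\in Z\cap X_\tau$. By \eqref{Z}, $M=\sup_{r\le\tau/2}r^{1/2}\sigma(x,r)$ is finite, and the Monotonicity Formula gives $\Phi_x\ge-CM$. Hence $rH_x'\ge-C(1+M)$ by \eqref{Hprime}. Integrating from $r$ to $\tau/2$, we obtain $H_x(r)\le C(1+M)\log(1/r)$. Now \eqref{supH} and the boundedness of $u$ yield $M^2\le C(1+M)$. Thus $M\le C$ and $\Phi_x\ge-C$. Both estimates pass to $S\cap X_\tau$ by the density of $Z$.

Finally $\Phi_x(\tau/2)\le C$ by \eqref{outer}. The Monotonicity Formula then gives the upper bounds for $\Phi_x$ and $\beta$.
\end{proof}

The nonlinear frequency of \cite[Theorem 7.1]{VW} takes in our problem the form
\[
F_x(r)=r\,\frac{\int_{B_r(x)}(|\nabla u|^2+\chi-1)}{\int_{\partial B_r(x)}u^2\dH}=1+\frac{\Phi_x(r)-\omega_n}{H_x(r)}.
\]
The following counterpart of \cite[Lemma 6.4]{VW} holds at every point of $S$, whatever its density.

\begin{proposition}[Frequency Estimate]\label{freq}
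Let $x\in S\cap X_\tau$ and $0<r,\rho\le\tau/4$. Then $|F_x(r)-1|\le C/H_x(r)$ whenever $H_x(r)>0$, and
\begin{equation}\label{doubling}
\sigma(x,\rho)^2\le C\big(1+\sigma(x,r)^2+|\log(\rho/r)|\big).
\end{equation}
\end{proposition}

\begin{proof}
The first claim follows from Lemma \ref{dens}. By \eqref{Hprime} and the same lemma, $tH_x'(t)=2(\Phi_x(t)-\omega_n)+O(1)$ is bounded on $(0,\tau/2)$. So $H_x(2\rho)\le H_x(r)+C|\log(2\rho/r)|$. Now use \eqref{supH} and $H_x(r)\le n\omega_n\sigma(x,r)^2$.
\end{proof}

\section{Blow-up limits}
The estimate \eqref{doubling} allows us to blow up without knowing that $u$ is Lipschitz continuous.

\begin{lemma}\label{comp}
Let $x^m\in S\cap X_\tau$, $r_m\searrow0$ and $\kappa_m\ge1$, with $\sigma(x^m,r_m)\le C\kappa_m$. Along a subsequence,
\[
u_m(x)=\frac{u(x^m+r_mx)}{\kappa_mr_m}
\]
converges locally uniformly and strongly in $W^{1,2}_\loc(\R^n)$ to a function $v$, the sets $S_m=(S-x^m)/r_m$ converge in the sense of Kuratowski to a closed set $S_0$, and $\kappa_m^{-2}\chi(x^m+r_m\,\cdot)$ converges weakly-$*$ to a function $\chi_0$. The function $v$ vanishes on $S_0$ and is harmonic outside $S_0$, and
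\begin{equation}\label{dv0}
\int\Big((|\nabla v|^2+\chi_0)\dv\phi-2\nabla v\,D\phi\,\nabla v\Big)=0\quad\text{for all }\phi\in C^1_0(\R^n;\R^n).
\end{equation}
\end{lemma}

\begin{proof}
Apply \eqref{doubling} first at $x^m$, and then at the nearby points of $S$. For large $m$ this gives $\sup_{B_\rho(y)}u_m\le C_R\rho^{1/2}$ whenever $y\in S_m\cap B_R$ and $\rho\le R$. Outside $S_m$ we have $|\Delta u_m|\le Cr_m$. So $u_m$ is locally bounded in $C^{0,1/2}$, and any limit $v$ vanishes on $S_0$ and is harmonic elsewhere. By \eqref{outer}, $u_m$ is locally bounded in $W^{1,2}$, and for $\eta\in C^\infty_0(\R^n)$
\[
\int\eta|\nabla u_m|^2\to\frac12\int v^2\Delta\eta=\int\eta|\nabla v|^2.
\]
The equality is obtained by testing $\Delta v=0$ with $\eta(v-\eps)^+$. So the convergence is strong, and \eqref{dv} passes to the limit.
\end{proof}

The first part of the next lemma is the splitting argument of \cite{W03} and \cite[Lemma 5.3]{VW}. From now on, homogeneous means homogeneous of degree $1$.

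\begin{lemma}\label{cone}
Let $v\in W^{1,2}_\loc(\R^n)$ be continuous, nonnegative, and harmonic in $\{v>0\}$. Assume one of the following:

{\rm(a)} $v$ is harmonic outside a non-empty closed set $P$, and homogeneous with respect to every point of $P$;

{\rm(b)} $v$ is homogeneous and vanishes on a hyperplane through the origin.

\noindent Then, after a rigid motion, $v=\alpha_+x_n^++\alpha_-x_n^-$ with $\alpha_\pm\ge0$. If in addition \eqref{dv0} holds, then $\chi_0-|\nabla v|^2$ is constant.
\end{lemma}

\begin{proof}
(a) We may assume that $0\in P$. Then $z\cdot\nabla v=0$ for every $z\in P$, so $v$ is invariant under the span $L$ of $P$ and vanishes on $L$. If $\dim L\le n-2$, then $L$ is removable, and $v=0$ by the minimum principle. If $\dim L\ge n-1$, the claim is clear.

(b) On each of the two hemispheres, $v$ has zero boundary values and is either zero or has Rayleigh quotient $n-1$. This is the first Dirichlet eigenvalue of the hemisphere, so $v$ is linear on each side.

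For $v$ of the stated form, \eqref{dv0} reads $\nabla(\chi_0-|\nabla v|^2)=0$.
\end{proof}

\begin{proposition}[Unbounded Slopes]\label{large}
If $\kappa_m=\sigma(x^m,r_m)\to\infty$ in Lemma \ref{comp}, then $v$ is a wedge.
\end{proposition}

\begin{proof}
We have $\sup_{B_1}v=1$ and $\chi_0=0$. Dividing \eqref{beta} by $\kappa_m^2$, we see that $v$ is homogeneous with respect to every point of $S_0$. Lemma \ref{cone} applies and gives $\alpha_+=\alpha_-$.
\end{proof}

We call $(v,\chi_0)$ an \emph{entire solution} if $v\ge0$ is Lipschitz continuous on $\R^n$ and harmonic in $\{v>0\}$, if $\chi_{\{v>0\}}\le\chi_0\le1$, and if \eqref{dv0} holds. By the proof of Lemma \ref{comp}, this class is closed under locally uniform limits with bounded Lipschitz constants, and such limits are strong in $W^{1,2}_\loc$. Theorem \ref{mon} holds for entire solutions with $K=0$. Hence their blow-up and blow-down limits at any zero $x$ are homogeneous. For homogeneous solutions $I=H$, and therefore
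\begin{equation}\label{top}
\Phi_x(0+)=\lim_{r\searrow0}A_x(r),\qquad\Phi_x(r)\le\omega_n\quad\text{for all }r>0.
\end{equation}

\begin{proposition}[Bounded Slopes]\label{liou}
If $(v,\chi_0)$ is an entire solution, then $v$ is a wedge or $|\nabla v|\le1$.
\end{proposition}

\begin{proof}
If $v$ has no zero, it is constant. Suppose that some zero has the highest density $\Phi_x(0+)=\omega_n$. By \eqref{top}, $v$ is homogeneous with respect to that point and $\chi_0=1$ a.e. Then every zero has density $\omega_n$, so $v$ is homogeneous with respect to every zero. By Lemma \ref{cone}, $v$ is a wedge or $v=0$. We may therefore assume that $v(0)=0$ and that no zero has density $\omega_n$.

\emph{Step 1: $\limsup|\nabla v(y)|\le1$ as $y\in\{v>0\}$ tends to a zero $x$.} We begin as in \cite{CLW}. Suppose that the upper limit is $\ell>1$ and is attained along $y^m\to x$. Let $z^m$ be a zero nearest to $y^m$, and let $\rho_m=|y^m-z^m|$. A subsequence of $v(z^m+\rho_m\,\cdot)/\rho_m$ converges to an entire solution $w$ with $|\nabla w|\le\ell$. There is a unit vector $y$ such that $w$ is harmonic in $B_1(y)$ and $|\nabla w(y)|=\ell$. By the strong maximum principle, $w$ is affine on the component of $\{w>0\}$ containing $B_1(y)$. After a rotation, $w=\ell x_n$ in $\{x_n>0\}$.

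Lemma \ref{cone}(b) applies to a blow-up limit of $w$ at $0$, with $\alpha_+=\ell$, and gives $\alpha_-^2\ge\ell^2-1>0$. So $w$ has density $\omega_n$ at $0$. For every $r>0$ the function $v$ then satisfies
\[
\Phi_x(r)=\lim\Phi_{z^m}(r)\ge\lim\Phi_{z^m}(\rho_m)\ge\omega_n,
\]
contrary to our assumption.

\emph{Step 2.} Let $\psi=\max(|\nabla v|,1)$ in $\{v>0\}$ and $\psi=1$ elsewhere. By Step 1, $\psi$ is continuous, bounded and subharmonic. Suppose that $L=\sup\psi>1$. By the mean value inequality, $\psi(R\,\cdot)\to L$ in $L^1_\loc$ as $R\to\infty$. So a limit $v_\infty$ of $v_R=v(R\,\cdot)/R$ satisfies $|\nabla v_\infty|=L$ a.e.

Let $h_R$ be the harmonic function in $B_1$ with the boundary values of $v_R$. Since $h_R\le L$, the maximum principle in $B_1\cap\{v_R>0\}$ gives
\[
h_R-v_R\le\frac{L}{L-1}\big(L-\psi(R\,\cdot)\big)\quad\text{in }B_1.
\]
In the limit $0\le h_\infty\le v_\infty$. As $v_\infty(0)=0$, we get $h_\infty=0$. Hence $v_\infty=0$, a contradiction.
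\end{proof}

\section{Steep points}
Closeness to a wedge does not by itself prevent the slope from drifting slowly from one scale to the next. In this section we rule out such a drift.

By a \emph{ball} we mean here a ball $B=B_r(x)\subset X$ with $x\in S$. We write $\sigma(B)=\sigma(x,r)$ and define the \emph{excess}
\[
E(B)=\frac1{r\sigma(B)}\min_{a\in\R^n}\ \sup_{y\in B}\big|u(y)-|a\cdot(y-x)|\big|,
\]
with $E(B)=1$ if $\sigma(B)=0$. Let $a(B)$ be a minimizing vector. Two balls are \emph{neighbors} if one contains the other and their radii differ by a factor of at most $2$; in particular each ball is its own neighbor. The \emph{distance} between two balls is the least number of steps in a chain of neighbors joining them.

\begin{lemma}\label{nb}
Let $B'\subset B$ be neighbors, with $E(B)\le1/10$. Then
\[
\Big|\log\frac{\sigma(B')}{\sigma(B)}\Big|\le10E(B),\qquad\min_\pm|a(B')\pm a(B)|\le CE(B)\sigma(B).
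\]
\end{lemma}

\begin{proof}
Let $B'=B_\rho(z)$, $a=a(B)$ and $e=E(B)\sigma(B)$. Then $||a|-\sigma(B)|\le e$. Since $u(z)=0$, we have $|u(y)-|a\cdot(y-z)||\le4e\rho$ in $B'$. Thus $|\sigma(B')-\sigma(B)|\le5e$, which gives the first estimate. Also, with $a'=a(B')$,
\[
\min_\pm|(a'\pm a)\cdot y|=\big||a'\cdot y|-|a\cdot y|\big|\le8e\quad\text{for }y\in B_1.
\]
One of the two signs works on half of $B_1$, and this gives the second estimate.
\end{proof}

The next lemma is proved by linearizing at a wedge, in the spirit of \cite{Si}. Its hypothesis involves both larger and smaller balls.

\begin{lemma}[Improvement of Excess]\label{improve}
There are an integer $k\ge2$ and $\delta_0\in(0,1/10]$ with the following property. Let $0<\delta\le\delta_0$, and let $B=B_r(x)$ be a ball with $x\in X_\tau$, $r\le\delta^2$ and $\sigma(B)\ge1$. If $E\le\delta$ for all balls within distance $k$ of $B$, then $E(B)\le\delta/2$.
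\end{lemma}

\begin{proof}
Otherwise there are counterexamples $B^m=B_{r_m}(x^m)$ with $k=m$ and $\delta=\delta_m\to0$. Let $\kappa_m=|a(B^m)|\ge1/2$, and choose coordinates in which $a(B^m)=\kappa_me_n$. Define $u_m$ and $S_m$ as in Lemma \ref{comp}. Then $|\Delta u_m|\le C\delta_m^2$ outside $S_m$. Applying Lemma \ref{nb} along a chain of concentric balls, we find for each $R\ge1$ and all large $m$ that
\begin{equation}\label{growth}
\big|u_m-|x_n|\big|\le C\delta_mR\log(2R)\quad\text{in }B_R.
\end{equation}
In particular $S_m\cap B_R\subset\{|x_n|\le C_R\delta_m\}$. So a subsequence of
\[
h_m=\big(\operatorname{sign}(x_n)u_m-x_n\big)/\delta_m
\]
converges in $C^1_\loc(\{x_n\ne0\})$ to a harmonic function $h$, with $|h|\le CR\log(2R)$ in $B_R$.

\emph{Step 1: continuity across the hyperplane.} Let $y_n=0$ and $0<\rho<1$. As $|x_n|$ is not harmonic in any neighborhood of $y$, there are $y^m\in S_m$ with $y^m\to y$. Put $R=|y|+1$. In the scaled variables, join $B_1$ to $B_{2R}$ by concentric balls, step to $B_R(y^m)$, and continue by concentric balls to $B_\rho(y^m)$. Lemma \ref{nb} along this chain gives affine functions $\lambda_m$ such that
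\[
\big|u_m-|x_n+\delta_m\lambda_m|\big|\le2\rho\delta_m\ \text{ in }B_\rho(y^m),\qquad|\nabla\lambda_m|\le C_R(1+|\log\rho|),
\]
and $|\lambda_m(y^m)|=|y^m_n|/\delta_m\le C_R$. Every limit $\lambda$ of $\lambda_m$ satisfies $|h-\lambda|\le2\rho$ in $B_\rho(y)\cap\{x_n\ne0\}$. Since $\rho$ is arbitrary, $h$ extends continuously to $\R^n$. Moreover,
\[
\limsup_{m\to\infty}\ \delta_m^{-1}\sup_{B_{\rho/2}(y)}\big|u_m-|x_n+\delta_mh|\big|\le4\rho.
\]
Cover $\overline{B_1}\cap\{x_n=0\}$ by finitely many such balls and let $\rho\to0$. We conclude that
\begin{equation}\label{unif}
\sup_{B_1}\big|u_m-|x_n+\delta_mh|\big|=o(\delta_m).
\end{equation}
In particular $h(0)=0$.

\emph{Step 2: $h$ is harmonic in $\R^n$.} By \eqref{dv}, the symmetric tensor
\[
T_m=\big(|\nabla u_m|^2+\kappa_m^{-2}(\chi-1-2G(u))(x^m+r_m\,\cdot)\big)\mathrm{Id}-2\nabla u_m\otimes\nabla u_m
\]
is divergence free. So is $T_0=\mathrm{Id}-2e_n\otimes e_n$. Let $\eta=\eta(x_1,\dots,x_{n-1})$ and $\zeta=\zeta(x_n)$ be smooth with compact support, with $\zeta=1$ near $0$. We test with
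\[
\phi=\zeta\,(\eta e_n-x_n\nabla\eta).
\]
The point of this choice is that the symmetric part of $D\phi$ is $O(|x_n|)$.

Let $\operatorname{supp}\phi\subset B_R$, and let $\Sigma_m=B_R\cap\{|x_n|\le C'\delta_m\}$ with $C'$ large. By \eqref{growth}, and by \eqref{outer} tested with a cut-off function of width $O(\delta_m)$, we have $\int_{\Sigma_m}|\nabla u_m|^2\le C\delta_m$. So $\Sigma_m$ contributes $O(\delta_m^2)$ to $\int(T_m-T_0):D\phi$. In $B_R\setminus\Sigma_m$, interior gradient estimates give $|T_m-T_0|\le C\delta_m/|x_n|$. Also, a.e.,
\[
\frac{T_m-T_0}{2\delta_m}\to\partial_nh\,\mathrm{Id}-e_n\otimes\nabla h-\nabla h\otimes e_n .
\]
By dominated convergence,
\[
0=\int\big(\partial_nh\dv\phi-\nabla h\cdot(\nabla\phi_n+\partial_n\phi)\big)=\int h\,\Delta(\eta\zeta).
\]
Here we integrated by parts in each half-space. There are no boundary terms, because $\dv\phi$ and $\nabla\phi_n+\partial_n\phi$ vanish on $\{x_n=0\}$.

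The identity $\int h\,\Delta(\eta\zeta)=0$ persists if $h$ is mollified in the first $n-1$ variables. The mollified function is continuous, and smooth up to the hyperplane from each side. The identity says that its two normal derivatives agree. It is therefore harmonic, and so is $h$.

By its growth, $h$ is linear. Then \eqref{unif} gives $E(B^m)=o(\delta_m)$, a contradiction.
\end{proof}

\begin{proposition}\label{iterate}
Let $\theta\ge1$, $0<\eps\le\delta_0$ and $0<r_0\le\min(\eps^2,\tau/8)$. Call a ball \emph{steep} if its center lies in $X_\tau$, its radius is at most $r_0$ and its slope is at least $\theta$. Suppose that $E\le\eps$ for every neighbor of a steep ball. Then
\[
\sigma(x,r)\le\theta e^{50k\eps}\quad\text{for all }x\in S\cap X_{2\tau}\text{ and }r\le r_0.
\]
\end{proposition}

\begin{proof}
Let $d(B)<\infty$ be the distance from $B$ to the set of balls that are not steep. We claim that
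\begin{equation}\label{decay}
E(B)\le2^{-j}\eps\quad\text{if }d(B)>jk.
\end{equation}
For $j=0$ this is the hypothesis. Assume it for $j$, and let $d(B)>(j+1)k$. All balls within distance $k$ of $B$ then have $E\le2^{-j}\eps$. Doubling the radius $r$ of $B$ a total of $(j+1)k$ times produces only steep balls, so $r\le2^{-(j+1)k}r_0\le(2^{-j}\eps)^2$. Lemma \ref{improve} completes the induction.

Next, for $x\in S\cap X_{2\tau}$ and integers $i\ge0$,
\begin{equation}\label{far}
d(B_r(x))>i\quad\text{if }r\le2^{-i}r_0\text{ and }\sigma(x,r)\ge\theta e^{30k\eps}.
\end{equation}
Indeed, take a shortest chain from $B_r(x)$ to a ball that is not steep. Along it $d$ decreases by $1$ at each step. By \eqref{decay} and Lemma \ref{nb}, $\log\sigma$ changes in total by at most $10(1+2k)\eps\le30k\eps$. So the last ball has slope at least $\theta$. If the chain had at most $i$ steps, the last ball would have radius at most $r_0$ and center within $r_0$ of $x$. It would then be steep.

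Suppose now that $\sigma(x,r)>\theta e^{50k\eps}$ for some $x\in S\cap X_{2\tau}$ and $r\le r_0$. As $Z$ is dense in $S$, we may assume that $x\in Z$. Let $B^i=B_{2^{-i}r}(x)$. If $\sigma(B^j)\ge\theta e^{30k\eps}$ for all $j\le i$, then \eqref{far}, \eqref{decay} and Lemma \ref{nb} give
\[
\log\frac{\sigma(B^0)}{\sigma(B^{i+1})}\le10\sum_{j\ge0}2^{-\lfloor j/k\rfloor}\eps=20k\eps.
\]
By induction $\sigma(B^i)\ge\theta e^{30k\eps}$ for all $i$. This contradicts \eqref{Z}.
\end{proof}

\begin{theorem}[Gradient Bound]\label{grad}
For each $\tau$, the gradient of $u$ is bounded in $X_\tau$. If $y^m\in X_\tau\setminus S$ and $\dist(y^m,S)\to0$, then $\limsup|\nabla u(y^m)|\le1$.
\end{theorem}

\begin{proof}
If a sequence as in Lemma \ref{comp} converges to a wedge, then the excess of the neighbors of $B_{r_m}(x^m)$ tends to $0$ uniformly. By Proposition \ref{large}, the hypothesis of Proposition \ref{iterate} therefore holds with $\eps=\delta_0$, provided that $\theta$ is large and $r_0$ is small. Since $\tau$ is arbitrary, we obtain $u\le C\dist(\cdot,S)$ near $S$ in each $X_\tau$. Interior estimates in $X\setminus S$ now bound the gradient.

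It follows that the limits in Lemma \ref{comp} with $\kappa_m=1$ are entire solutions. By Proposition \ref{liou}, those with $\sup_{B_1}v>1$ are wedges. So the hypothesis of Proposition \ref{iterate} holds for every $\theta>1$ and every $\eps\le\delta_0$, provided that $r_0$ is small. Consequently all these limits satisfy $\sup_{B_1}v\le1$, and then $|\nabla v|\le1$ by Proposition \ref{liou}.

Finally, take for $x^m$ a point of $S$ nearest to $y^m$, and let $r_m=|y^m-x^m|$. The convergence holds in $C^1$ near the limit of $(y^m-x^m)/r_m$, and the second claim follows.
\end{proof}

\section{Level sets near the free boundary}
From now on $X=\R^n$, $0<|\Om|<\infty$ and $f\in C^\infty((0,\infty))$. By Theorem \ref{grad}, $u$ is Lipschitz continuous on $\R^n$. It is smooth in $U=\{u>0\}$. Let $O$ be the largest open set in which $\chi=0$ a.e.

Almost every $s>0$ is a regular value of $u$, and in this section $s$ denotes such a value. Put
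\[
\mu_s=|\nabla u|\,\mathcal H^{n-1}\lfloor\{u=s\}=\Delta(u-s)^++f(u)\chi_{\{u>s\}}.
\]
As $s\to0$ these measures converge to $\mu=\Delta u+f(u)\chi_U\ge0$, which is supported in $\partial U$. Since $u$ is Lipschitz and $|U|<\infty$,
\begin{equation}\label{ahl}
\mu(B_r(x))+\mu_s(B_r(x))\le Cr^{n-1}\quad\text{for all }x\text{ and }r.
\end{equation}
The next lemma adapts standard facts; see \cite{W03}, \cite[Section 4]{VW} and \cite[Section 3]{KW}.

\begin{lemma}\label{struct}
{\rm(i)} $\Phi_x(r)\ge\omega_n/2-Cr$ for $x\in\partial U$ and $r\le1$.

{\rm(ii)} For some $R$, we have $\overline U\subset B_R$ and $|\Om\setminus B_R|=0$.

{\rm(iii)} $|\nabla\chi|(B_r(x))\le Cr^{n-1}$. In particular $\Om$ has finite perimeter.

{\rm(iv)} If $x\in\partial^*\Om$ has inner normal $e$, then $u(x+ry)/r\to(y\cdot e)^+$ as $r\searrow0$, locally uniformly and in $C^1_\loc(\{y\cdot e>0\})$.
\end{lemma}

\begin{proof}
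(i) At any zero $x$ of $u$, the Monotonicity Formula shows that $\Phi_x(r)+Cr$ is non-decreasing and that $\beta(x,1)\le C$. So blow-up limits at $x$ are homogeneous, and $\Phi_x(0+)=\lim A_x(r)$. This is at least $\omega_n/2$ if $x$ lies on the boundary of an open ball contained in $U$. Such points are dense in $\partial U$, and $\Phi_x(r)$ is continuous in $x$.

(ii) For fixed $r$ we have $\Phi_x(r)\le Cr^{-n}|\Om\cap B_r(x)|\to0$ as $|x|\to\infty$. By (i), $\partial U$ is bounded, and hence so is $U$. By \eqref{dv}, $\chi$ is constant outside a large ball.

(iii) Let $u_\eps$ be a mollification of $u$. By \eqref{dv}, $\nabla\chi=2f(u)\nabla u+\lim_{\eps\to0}2\nabla u_\eps\Delta u_\eps$ in the sense of distributions. Now use \eqref{ahl}.

(iv) Every blow-up limit is homogeneous and has $\chi_0=\chi_{\{y\cdot e>0\}}$, so it vanishes in $\{y\cdot e\le0\}$. Lemma \ref{cone} shows that it equals $(y\cdot e)^+$.
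\end{proof}

By (ii) and \eqref{ahl}, the measures $\mu$ and $\mu_s$ have uniformly bounded mass. Define
\[
\gamma_s(y)=\int\frac{s\,\beta(x,\sqrt s)}{(s+|x-y|)^n}\,d\mu(x).
\]
By \eqref{ahl} and dominated convergence,
\begin{equation}\label{gamma}
\int\gamma_s\,d\mu_s\le C\int\beta(x,\sqrt s)\,d\mu(x)\to0\quad\text{as }s\to0.
\end{equation}

We write $x=(x_1,x')$ and consider the lines on which $x'$ is constant. By Sard's theorem almost every such line is transversal to $\{u=s\}$. On a transversal line, $\{u>s\}$ consists of finitely many intervals $(a_j,b_j)$, numbered from left to right, with midpoints $m_j$. We call the components of $\{u\le s\}$ on the line \emph{gaps}. Each point $a_j$ or $b_j$ is an endpoint of exactly one gap. Let $g=|\nabla u|^2$.

\begin{lemma}\label{local}
For each $\delta\in(0,1)$ there is $\eta>0$ with the following property. Let $s<\eta$, and let $y$ be an endpoint of a gap, with $|\partial_1u(y)|\ge\delta$ and $\gamma_s(y)<\eta$. Then either the gap meets $O$, or it has a second endpoint $\tilde y$ and
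\begin{equation}\label{pair}
g(y)\le1+\delta^2,\qquad|g(\tilde y)-g(y)|\le\delta^2.
\end{equation}
\end{lemma}

\begin{proof}
Suppose that the claim fails at points $y^m$, with $s_m\to0$ and $\gamma_{s_m}(y^m)\to0$. A subsequence of $u(y^m+s_m\,\cdot)/s_m$ converges to an entire solution $(v,\chi_0)$. The convergence holds in $C^1_\loc(\{v>0\})$, so $v(0)=1$ and $|\partial_1v(0)|\ge\delta$. By Lemma \ref{struct}(iii), $\chi_0$ takes only the values $0$ and $1$. Being nonnegative and non-constant, $v$ is not harmonic in $\R^n$. Hence $\dist(y^m,S)=O(s_m)$, and $|\nabla v(0)|\le1$ by Theorem \ref{grad}.

The rescalings of $\mu$ converge to $\Delta v$. Since $\gamma_{s_m}(y^m)\to0$, each $z\in\operatorname{supp}\Delta v$ is a limit of points $z^m$ with $\beta(y^m+s_mz^m,\sqrt{s_m})\to0$. So $v$ is homogeneous with respect to $z$. By Lemma \ref{cone}, $v=|1+a\cdot x|$ or $v=(1+a\cdot x)^+$, with $a_1\ne0$.

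In the first case $v$ returns to the value $1$ along the $x_1$-axis, transversally and with the same value of $|\nabla v|$. So \eqref{pair} holds for large $m$.

In the second case $\chi_0=1-|a|^2$ in $\{v=0\}$, and therefore $\chi_0=0$ there. Choose $z$ on the $x_1$-axis with $B_2(z)\subset\{v=0\}$. For large $m$ the point $y^m+s_mz$ lies in the gap. By Lemma \ref{struct}(i) with $r=s_m$, the ball of radius $s_m$ around this point does not meet $\partial U$. It is not contained in $U$, because $\chi_0=0$. So $u=0$ in that ball. By \eqref{dv}, $\chi$ is constant there, hence zero. Thus the gap meets $O$.
\end{proof}

The following quantity will turn out to bound from below the first variation of the Dirichlet integral under symmetrization.

\begin{proposition}\label{sign}
Let
\[
Q(s)=\int_{\R^{n-1}}q_s(x')\,dx',\qquad q_s(x')=\sum_jm_j\big(g(b_j,x')-g(a_j,x')\big).
\]
Then $\liminf_{s\to0}Q(s)\ge0$.
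\end{proposition}

\begin{proof}
We let $s\to0$ along a sequence, and omit $x'$ from the notation. We use the slicing theorem for sets of finite perimeter \cite[Theorem 3.108]{AFP}. On almost every line, $\Om$ agrees a.e. with a finite union of bounded intervals with disjoint closures. Their endpoints, which we call \emph{jumps}, belong to $\partial^*\Om$, and the normal there has non-zero first component. The number $P(x')$ of jumps is integrable. We may also assume that on the line $\chi=1$ a.e. in $U$ and $\chi=0$ a.e. in $O$.

Fix $\delta$ and let $s<\eta$. Call an endpoint \emph{typical} if it satisfies the hypotheses of Lemma \ref{local}. Let $N_s(x')$ be the number of typical endpoints, and let $Y_s(x')$ be the sum of $g$ over all other endpoints. By the area formula and \eqref{gamma},
\begin{equation}\label{err}
\int N_s\le\frac C\delta,\qquad\int Y_s\le\int_{\{|\partial_1u|<\delta\}\cup\{\gamma_s\ge\eta\}}|\partial_1u|\,d\mu_s\le C\delta+o(1).
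\end{equation}

We group the terms of $q_s$ according to gaps, recalling that $|m_j|\le R$. Call a gap \emph{outer} if it contains a jump. If the line meets $\{u>s\}$, then the unbounded gaps and the gaps meeting $O$ are outer. Call a gap a \emph{wall} if it is not outer and has a typical endpoint. By \eqref{pair}, a wall $[b_j,a_{j+1}]$ contributes
\begin{equation}\label{wall}
m_jg(b_j)-m_{j+1}g(a_{j+1})\ge-(m_{j+1}-m_j)-3R\delta^2.
\end{equation}
The gaps that are neither outer nor walls contribute at least $-RY_s$ in total. The outer gaps have at most $2P$ endpoints. Since $m_j$ is increasing in $j$, it follows that
\[
\tilde q_s:=q_s+3R\delta^2(N_s+P)+RY_s\ge-C(1+P).
\]

Now fix the line and let $s$ be small, depending on the line. By Lemma \ref{struct}(iv), each interval of $\Om$ contains a non-empty group of consecutive intervals $(a_i,b_i),\dots,(a_l,b_l)$, and $|g(a_i)-1|\le\delta^2$, $|g(b_l)-1|\le\delta^2$. The points $a_i$, $b_l$ of all groups are exactly the endpoints of the outer gaps. For each group they contribute at least $m_l-m_i-2R\delta^2$. The differences $m_{j+1}-m_j$ in \eqref{wall}, taken over the walls of that group, add up to at most $m_l-m_i$. Hence $\tilde q_s(x')\ge0$ for all small $s$.

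Fatou's lemma on $\{|x'|<R\}$ gives $\liminf\int\tilde q_s\ge0$. By \eqref{err}, $\liminf Q(s)\ge-C\delta$, and $\delta$ is arbitrary.
\end{proof}

\section{Conclusion}
We recall from \cite{Br} the continuous Steiner symmetrization $M\mapsto M^t$, $t\ge0$, of sets $M\subset\R$ of finite measure. It preserves measure and inclusions. If $M$ is a finite union of intervals with disjoint closures, then, until two of them meet, each is translated so that its midpoint $m$ moves to $e^{-t}m$. For a Lipschitz function $w\ge0$ with compact support, $w^t$ is obtained by applying this operation to the superlevel sets of $w$ on each line in the $x_1$-direction. We use the following results of \cite{Br}.

\begin{itemize}
\item[(S1)] The function $w^t$ is Lipschitz and equimeasurable with $w$, and $\int|\nabla w^t|^2\le\int|\nabla w|^2$. The operation commutes with $w\mapsto(w-c)^+$ and $w\mapsto\min(w,c)$ for $c>0$.
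\item[(S2)] (\cite[Theorems 6.1 and 6.2]{Br}.) Suppose that $w\in C^1(\{w>0\})$, and that in every rotated coordinate system $\int|\nabla w^t|^2-\int|\nabla w|^2=o(t)$ as $t\searrow0$. Then $\{w>0,\nabla w\ne0\}$ is a countable union of open annuli, possibly of inner radius zero. On each of them $w$ is radial and decreasing, and in the enclosed ball $w$ is at least as large as on the annulus.
\end{itemize}

\begin{lemma}\label{hadamard}
Let $s>0$ be a regular value of $u$, and let $w=(u-s)^+$. Then
\[
\liminf_{t\searrow0}\frac1t\int\big(|\nabla w^t|^2-|\nabla w|^2\big)\ge Q(s).
\]
\end{lemma}

This is a Hadamard formula on the smooth set $\{u>s\}$; compare \cite{BH}. It is proved in the Appendix.

\begin{theorem}\label{main}
Let $f\in C^0([0,\infty))\cap C^\infty((0,\infty))$, and let $(u,\Om)$ be a variational solution in $\R^n$ with $0<|\Om|<\infty$. Then $\{u>0\}$ is a finite union of disjoint open balls and agrees with $\Om$ up to a null set. In each ball $u$ is radial, with $|\nabla u|=1$ on the boundary.
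\end{theorem}

\begin{proof}
Let $w_s=(u-s)^+$ and $e_s(t)=\int(|\nabla w_s^t|^2-|\nabla w_s|^2)$. For $0<s<s_0$ we have $w_s=w_{s_0}+\min(w_s,s_0-s)$, and the Dirichlet integral is additive for this decomposition. So (S1) gives $e_s(t)\le e_{s_0}(t)\le0$. By Lemma \ref{hadamard} and Proposition \ref{sign}, $e_{s_0}(t)=o(t)$. The direction was arbitrary, so (S2) applies to $w_{s_0}$ for every $s_0>0$.

Each component $U_j$ of $U$ contains a point where $\nabla u\ne0$. It therefore contains an annulus on which $u$ is radial, together with the enclosed ball. The angular derivatives of $u$ about its center solve $\Delta\varphi+f'(u)\varphi=0$ in $U_j$ and vanish on the annulus. By unique continuation they vanish in $U_j$. So $u$ is constant along rotation orbits in $U_j$, and these orbits cannot reach $\partial U_j$. Thus $U_j$ is rotation invariant. Being bounded and connected and containing the center, it is a ball, say of radius $R_j$.

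By the radial equation, $u\in C^1(\overline{U_j})$, and $|\nabla u|$ has a constant value $\theta_j\le CR_j$ on $\partial U_j$. Integrating by parts,
\[
\int_{U_j}\Big(\big(|\nabla u|^2-2G(u)\big)\dv\phi-2\nabla u\,D\phi\,\nabla u\Big)=-\theta_j^2\int_{U_j}\dv\phi.
\]
Summing over $j$ and using \eqref{dv}, we see that $\chi-\sum_j\theta_j^2\chi_{U_j}$ is constant, hence zero. Since $\chi=1$ a.e. in $U_j$, we get $\theta_j=1$ and $\chi=\chi_U$ a.e. Finally $R_j\ge1/C$, so there are only finitely many balls.
\end{proof}

\begin{proof}[Proof of Theorems A and B]
Theorem B is contained in Lemma \ref{dens}, Theorem \ref{grad} and Theorem \ref{main}.

Let $\Om$ be critical for $\Lambda_q$. By Lemma \ref{arevar} and Theorem \ref{main}, it is a finite union of disjoint balls. For $q=1$ each has radius $n/c$, and for $q=2$ each has first eigenvalue $c$. So the radii are equal.

Conversely, let $\Om$ be such a union. As the spheres meet in only finitely many points, every competitor for $\Lambda_q(\Om)$ has zero trace on each sphere. So there is a minimizer $v$ with the same radial profile in all the balls. Let $\kappa$ be the value of $|\nabla v|^2$ on the spheres. Using $v\circ(\mathrm{id}+t\phi)^{-1}$ as a competitor in $\Om_t$ and integrating by parts as above, we obtain $J(\Om_t)\le J(\Om)+O(t^2)$. This implies \eqref{crit}.
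\end{proof}

\section{Appendix}
\begin{proof}[Proof of Lemma \ref{arevar}]
Let $\Lambda=\Lambda_q(\Om)$. For an admissible $v$, the Rayleigh quotient of $v\circ(\mathrm{id}+t\phi)^{-1}$ plus $\kappa|\Om_t|$ equals $\int|\nabla v|^2+\kappa|\Om|+tL_v(\phi)+O(t^2)$, uniformly for $v$ bounded in $W^{1,2}$. Here $L_v(\phi)$ depends continuously on $v$, and for a minimizer
\[
L_v(\phi)=\int\Big(\big(|\nabla v|^2-\tfrac2q\Lambda|v|^q+\kappa\chi\big)\dv\phi-2\nabla v\,D\phi\,\nabla v\Big).
\]
Minimizers for $\Om_t$, pulled back to $\Om$ and normalized, form a minimizing family $v_t$ for $\Lambda$. They satisfy $J(\Om_t)-J(\Om)\ge tL_{v_t}(\phi)+O(t^2)$. Since $|\Om|<\infty$, the embedding into $L^q$ is compact, and a subsequence of $v_t$ converges strongly in $W^{1,2}$ to a minimizer. So by \eqref{crit}, for each $\phi$ there is a minimizer $v$ with $L_v(\phi)\le0$.

For $q=1$ the minimizer is unique up to sign, and hence $L_v=0$. For $q=2$ the first eigenspace is finite-dimensional and closed under taking absolute values. It therefore has an orthonormal basis of nonnegative functions $v_i$ with $v_iv_j=0$ for $i\ne j$. For $v=\sum c_iv_i$ with $\sum c_i^2=1$ we have $L_v=\sum c_i^2L_{v_i}$. If $0$ were not in the convex hull of the $L_{v_i}$, some $\phi$ would make all $L_{v_i}(\phi)$ positive. Thus in both cases $L_v=0$ for a nonnegative minimizer $v$.

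Take $\phi(x)=x\eta(x/R)$, with $\eta=1$ near $0$, and let $R\to\infty$. This gives $n\kappa|\Om|=(2n/q-n+2)\Lambda$, so $\kappa>0$. The Euler--Lagrange equation $-\Delta v=\Lambda v^{q-1}$ holds for all test functions vanishing a.e. outside $\Om$. As in \eqref{outer}, it implies $-\Delta v\le\Lambda v^{q-1}$ in $\R^n$, so $v$ is bounded. Hence $u=v/\sqrt\kappa$ has the required properties.
\end{proof}

\begin{proof}[Proof of Lemma \ref{hadamard}]
Let $W=\{u>s\}$. We first note that
\begin{equation}\label{speed}
\min_{|h|\le Rt}w(x+he_1)\le w^t(x)\le\max_{|h|\le Rt}w(x+he_1).
\end{equation}
Indeed, subintervals of $[-R,R]$ move with speed at most $R$. For the first inequality, compare a superlevel set on a line with an interval contained in it. For the second, compare it with at most two intervals that cover it and avoid a neighborhood of $x_1$. In particular $|w^t-w|\le Ct$, and $w^t=0$ at distance greater than $Rt$ from $W$.

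By equimeasurability,
\[
0=\int\big(G(s+w^t)-G(s+w)\big)=\int_Wf(u)(w^t-w)+O(t^2).
\]
Integrating by parts in $W$, we therefore obtain
\begin{equation}\label{expand}
\int\big(|\nabla w^t|^2-|\nabla w|^2\big)=-2\int_{\partial W}|\nabla u|\,w^t\dH+\int|\nabla(w^t-w)|^2+O(t^2).
\end{equation}

Let $\Gamma$ be the relatively open set of points of $\partial W$ lying on transversal lines. For $x$ near a point of $\Gamma$, let $m(x)$ be the midpoint of the interval of $\{u>u(x)\}$, on the line through $x$, that has $x$ as an endpoint. By the implicit function theorem $m$ is smooth. On nearby lines, and at levels near $s$, the intervals are uniformly separated. Higher levels do not interfere, by \eqref{speed}. So near the given point, for small $t$,
\[
w^t=w\circ\Psi_t^{-1},\qquad\Psi_t(x)=x+(e^{-t}-1)m(x)e_1.
\]
Thus $\partial W$ moves there with normal velocity $V=-m\nu_1$, and $w^t/t\to|\nabla u|V^+$ on $\Gamma$. In the layer between $\partial W$ and $\Psi_t(\partial W)$, one of the functions $w$, $w^t$ vanishes, while the squared gradient of the other is $g+o(1)$. Hence
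\[
\liminf_{t\searrow0}\frac1t\int|\nabla(w^t-w)|^2\ge\int_\Gamma g|V|\dH.
\]

The set $\partial W\setminus\Gamma$ projects to a null set of $\R^{n-1}$. So $\partial_1u=0$ at $\mathcal H^{n-1}$-a.e. point of it, and at such points $w^t=o(t)$ by \eqref{speed}. Divide \eqref{expand} by $t$ and use dominated convergence. The lower limit is at least
\[
\int_\Gamma g\,(|V|-2V^+)\dH=\int_\Gamma g\,m\,\nu_1\dH=Q(s).\qedhere
\]
\end{proof}

\begin{thebibliography}{99}
\bibitem{AFP} L. Ambrosio, N. Fusco and D. Pallara, \emph{Functions of bounded variation and free discontinuity problems}, Oxford University Press, 2000.
\bibitem{Br} F. Brock, \emph{Continuous rearrangement and symmetry of solutions of elliptic problems}, Proc. Indian Acad. Sci. Math. Sci. 110 (2000), 157--204.
\bibitem{Br2} F. Brock, \emph{Symmetry for a general class of overdetermined elliptic problems}, NoDEA Nonlinear Differential Equations Appl. 23 (2016).
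\bibitem{BH} F. Brock and A. Henrot, \emph{A symmetry result for an overdetermined elliptic problem using continuous rearrangement and domain derivative}, Rend. Circ. Mat. Palermo 51 (2002), 375--390.
\bibitem{CLW} L. A. Caffarelli, C. Lederman and N. Wolanski, \emph{Uniform estimates and limits for a two phase parabolic singular perturbation problem}, Indiana Univ. Math. J. 46 (1997), 453--489.
\bibitem{DM} M. G. Delgadino and F. Maggi, \emph{Alexandrov's theorem revisited}, Anal. PDE 12 (2019), 1613--1642.
\bibitem{DHN} G. De Philippis, J. Hirsch and M. Nahon, \emph{Optimal regularity for vectorial, higher order and non-minimizing Bernoulli problems}, arXiv:2609.12180.
\bibitem{FR} X. Fern\'andez-Real, \emph{Overview and recent progress on the classical Bernoulli free boundary problem}, arXiv:2611.26636.
\bibitem{FZ} A. Figalli and Y. R.-Y. Zhang, \emph{Serrin's overdetermined problem in rough domains}, J. Eur. Math. Soc. (2025).
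\bibitem{GL} N. Garofalo and J. L. Lewis, \emph{A symmetry result related to some overdetermined boundary value problems}, Amer. J. Math. 111 (1989), 9--33.
\bibitem{KW} D. Kriventsov and G. S. Weiss, \emph{Rectifiability, finite Hausdorff measure, and compactness for non-minimizing Bernoulli free boundaries}, Comm. Pure Appl. Math. 78 (2025); arXiv:2306.10131.
\bibitem{LY} Q. Li and H. Yang, \emph{Rigidity of stationary domains for Robin torsion in the plane}, arXiv:2611.21050.
\bibitem{Pr} J. Prajapat, \emph{Serrin's result for domains with a corner or cusp}, Duke Math. J. 91 (1998), 29--31.
\bibitem{Se} J. Serrin, \emph{A symmetry problem in potential theory}, Arch. Rational Mech. Anal. 43 (1971), 304--318.
\bibitem{Si} L. Simon, \emph{Cylindrical tangent cones and the singular set of minimal submanifolds}, J. Differential Geom. 38 (1993), 585--652.
\bibitem{VW} E. Varvaruca and G. S. Weiss, \emph{A geometric approach to generalized Stokes conjectures}, Acta Math. 206 (2011), 363--403.
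\bibitem{Vo} A. L. Vogel, \emph{Symmetry and regularity for general regions having a solution to certain overdetermined boundary value problems}, Atti Sem. Mat. Fis. Univ. Modena 40 (1992), 443--484.
\bibitem{We} H. F. Weinberger, \emph{Remark on the preceding paper of Serrin}, Arch. Rational Mech. Anal. 43 (1971), 319--320.
\bibitem{W98} G. S. Weiss, \emph{Partial regularity for weak solutions of an elliptic free boundary problem}, Comm. Partial Differential Equations 23 (1998), 439--455.
\bibitem{W03} G. S. Weiss, \emph{A singular limit arising in combustion theory: fine properties of the free boundary}, Calc. Var. Partial Differential Equations 17 (2003), 311--340.
\end{thebibliography}
\end{document}
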